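\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\conv{\operatorname{conv}}
\newcommand\Int{\operatorname{int}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Id{\mathrm{id}}

\numberwithin{equation}{section}

\begin{document}
\title[Stein manifolds as domains in complex affine space]{The Oka principle for open embeddings \\ of Stein manifolds \\ into complex affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that only topological obstructions can prevent a Stein manifold of dimension $n\geq 3$ from being biholomorphic to a domain in $\C^n$.  In particular, every contractible Stein manifold of dimension $n\geq3$ is such a domain.
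\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

\noindent
By Koebe's general uniformisation theorem, an open Riemann surface that is homeomorphic to a domain in $\C$ is biholomorphic to one.  In higher dimensions, open Riemann surfaces give way to Stein manifolds, which were introduced as an abstraction of domains of holomorphy.  It is natural to ask which Stein manifolds actually are domains of holomorphy.  We answer this question in every dimension $n\geq3$.

The main source of injective holomorphic maps into $\C^n$, $n>1$, is the group $\Aut\C^n$, through the theory of Anders\'en and Lempert \cite{AL} and Forstneri\v c and Rosay \cite{FR}.  Forstneri\v c and L\'arusson showed that holomorphic families of automorphisms satisfy an Oka principle with approximation \cite{FL}.  An automorphism, however, only moves an embedding that is already given.  Here we use holomorphic families of automorphisms of $\C^{n-1}$ to enlarge the set on which an embedding into $\C^n$ is defined.

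Let $X$ be a complex manifold of dimension $n$ with complex structure $J$.  A {\em formal embedding} of $X$ is a smooth embedding $f:X\to\C^n$ onto an open set, together with a homotopy of almost complex structures from $f^*J_{\rm st}$ to $J$.  An injective holomorphic map, or {\em univalent} map for short, is a formal embedding with the constant homotopy.  Our main result is the analogue of Koebe's theorem.

\begin{theorem}\label{th:main}
A Stein manifold of dimension $n\geq3$ is biholomorphic to a domain in $\C^n$ if and only if it has a formal embedding.
\end{theorem}

No finiteness condition is imposed on the manifold.  The theorem follows from an Oka principle with approximation.  Call a compact subset of $\C\times\C^{n-1}$ {\em fibrewise convex} if its intersection with each hyperplane $\{c\}\times\C^{n-1}$ is polynomially convex.  Polynomially convex sets have this property.

\begin{theorem}\label{th:OP}
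Let $X$ be a Stein manifold of dimension $n\geq3$ and $K$ be a compact $\cO(X)$-convex subset, possibly empty.  Let $f$ be a formal embedding of $X$ that is holomorphic, with constant homotopy, near $K$, and suppose that $f(K)$ is fibrewise convex.  Then $f$ can be approximated uniformly on $K$ by univalent maps $\phi:X\to\C^n$ such that
\begin{itemize}
\item[\rm (a)] on every compact domain in $X$, the map $\phi$ is homotopic to $f$ through formal embeddings, and
\item[\rm (b)] $\phi(A)$ is fibrewise convex for every compact $\cO(X)$-convex set $A$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:contractible}
Every contractible Stein manifold of dimension $n\geq3$ is biholomorphic to a domain in $\C^n$.
\end{corollary}

This applies to all smooth contractible affine varieties of dimension at least $3$, such as the Koras-Russell cubic.  It also applies to all simply connected complete K\"ahler manifolds of nonpositive sectional curvature in these dimensions, since they are Stein \cite{Wu}.  The domain cannot in general be bounded, even when the curvature is negatively pinched \cite{OAI}.

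A second consequence concerns the Loewner equation.  It was known for starlike domains \cite{ABW} and in some further cases \cite{GP}.

\begin{corollary}\label{cor:Loewner}
Every evolution family on a complete hyperbolic domain in $\C^n$, $n\geq3$, has an associated Loewner chain with values in $\C^n$.
\end{corollary}

Theorem \ref{th:main} should be contrasted with Eliashberg's construction of Stein structures \cite{E}; see also \cite{CE,FS,Gompf}.  Under our hypotheses, his method yields a domain of holomorphy {\em diffeomorphic} to $X$, obtained by thinning the handles of $X$.  Our point is that the complex structure does not change.

For a fixed complex structure, Forstneri\v c proved the homotopy principle for submersions $X\to\C^q$, $q<n$ \cite{F2003}.  The old problem of whether a parallelisable Stein manifold immerses into $\C^n$ (see \cite[p.~70]{Gromov} and \cite[Problem 1]{F2003}) is the subject of the recent preprint \cite{Imm}.  Injectivity is not a local condition, and it calls for different methods.  We do not settle the case $n=2$.  It includes the question of whether every open Riemann surface $M$ embeds, not necessarily properly, into $\C^2$, as one sees by taking $X=M\times\C$.

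We follow the bumping scheme of \cite{F2003} and use the splitting lemma proved there.  Suppose that a bump is a tube over a plane domain, and that the first component of the embedding is constant on the cross-sections of the tube.  Then the embedding can be extended inside holomorphic families of Fatou-Bieberbach domains that avoid the image constructed so far (Section \ref{sec:tubes}).  This step builds on ideas of Kusakabe \cite{Kus} and of Forstneri\v c and Wold \cite{FW}, and it is where we need $n-1\geq2$.

The main new step, in Section \ref{sec:box}, turns a bump into such a tube within an arbitrarily small neighbourhood of the set already embedded.  It uses shears of high degree, a device familiar from constructions of Fatou-Bieberbach domains \cite{RR,Ste}.  It requires the base of the bump to be a box, and in Section \ref{sec:noncritical} we reduce to this case by induction over the faces of a polytope.  Critical points are treated in Section \ref{sec:critical}.

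\section{Preliminaries}
\label{sec:prelim}

\noindent
In this section we fix notation and state the tools that we need.  Throughout, $n=m+1$ with $m\geq2$.  A map is holomorphic, or univalent, on a compact set if it is so on some neighbourhood of the set.  For sets $E_k$ and a compact set $E$, we write $E_k\to E$ if every neighbourhood of $E$ contains $E_k$ for large $k$.

For $E\subset\C\times\C^m$, let $E_c\subset\C^m$ be the fibre over $c\in\C$, and let $E|\Sigma$ be the part of $E$ over $\Sigma\subset\C$.  If $E$ is compact, its {\em fibrewise hull} $E^\vee$ is the set whose fibres are the polynomial hulls $\widehat{E_c}$.  We shall use the following properties, and their analogues for ordinary hulls.
\begin{itemize}
\item[(H1)] $E^\vee$ is compact, and $E_k\to E$ implies $E_k^\vee\to E^\vee$.
\item[(H2)] Let $U$ be closed and $Z=(E\cap U)\cup(E^\vee\cap\partial U)$.  Then $E^\vee\cap U\subset Z^\vee$.  A continuous plurisubharmonic function near $E^\vee\cap U$ has the same supremum on $E^\vee\cap U$ as on $Z$.
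\item[(H3)] Suppose that a polynomially convex set is a disjoint union of compact sets $H_1,\ldots,H_r$, and that $E_i\subset H_i$ are compact.  Then $\widehat E_i\subset H_i$, and $\bigcup\widehat E_i$ is the hull of $\bigcup E_i$.
\item[(H4)] Let $U$ be open in a Stein manifold $X$ of dimension $n$, let $g:U\to\C^n$ be univalent, and let $E\subset U$ be compact.  If $g(E)^\vee\subset g(U)$, then $g^{-1}(g(E)^\vee)$ lies in the $\cO(X)$-hull of $E$.
\end{itemize}
Property (H1) holds because a polynomial that separates a point from $E_c$ still does so for nearby data.  Property (H2) is Rossi's local maximum principle in each fibre, and (H3) follows from the Oka-Weil theorem; see \cite{Stout}.  For (H4), apply (H2) to $|u\circ g^{-1}|$ with $u\in\cO(X)$.

A univalent map $\phi$ on a compact $\cO(X)$-convex set $A$ is called {\em admissible} if $\phi(A)$ is fibrewise convex.  By (H1) and (H4), $\phi$ is then admissible on every compact $\cO(X)$-convex subset of a small neighbourhood of $A$.  Moreover, every map sufficiently close to $\phi$ on a fixed neighbourhood of $A$ is admissible on $A$.

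We rely on three known theorems.
\begin{itemize}
\item[(T1)] {\em The splitting lemma} \cite[Theorem 4.1]{F2003}.  Let $A$ and $B$ be compact subsets of a complex manifold such that $A\cup B$ is a Stein compact and $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$.  A univalent map $\gamma$ close to the identity on a fixed neighbourhood of $A\cap B$ can be written near $A\cap B$ as $\beta\circ\alpha^{-1}$.  Here $\alpha$ and $\beta$ are univalent on fixed neighbourhoods of $A$ and $B$, and they tend to the identity as $\gamma$ does.  If the manifold is $\C\times\C^m$ and $\gamma$ preserves the first coordinate, then $\alpha$ and $\beta$ may be taken to preserve it.
\item[(T2)] {\em The parametric Anders\'en-Lempert theorem} \cite{K2005}, \cite[Theorem 4.12.3]{Fbook}.  Let $\theta_t$, $t\in[0,1]$, be a piecewise smooth isotopy of univalent maps near a compact set $E\subset\C\times\C^m$, preserving the first coordinate, with $\theta_0=\Id$ and every $\theta_t(E)$ polynomially convex.  Then, on some neighbourhood of $E$, the map $\theta_1$ is a uniform limit of automorphisms of $\C\times\C^m$ that preserve the first coordinate.
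\item[(T3)] The complement of a polynomially convex compact subset of $\C^m$, $m\geq 2$, is connected and simply connected \cite{F1994}.
\end{itemize}
If $f$ and $g$ are univalent on $A$ and $B$ and $\gamma=g^{-1}\circ f$ is as in (T1), then $f\circ\alpha$ and $g\circ\beta$ define one map near $A\cup B$.  We say that it is obtained by {\em gluing} $f$ and $g$.

\begin{lemma}\label{lem:FB}
For every closed ball $B\subset\C^m$ there is a univalent map $\Phi:\C^m\to\C^m\setminus B$ such that $B\cup\Phi(L)$ is polynomially convex whenever $L$ is.
\end{lemma}

\begin{proof}
Take a closed ball $B'$ disjoint from $B$, so that $B\cup B'$ is polynomially convex.  Let $\theta$ be an automorphism that approximates, near each ball, the contraction by $\frac12$ about its centre.  The basin of the fixed point in $B'$ is the image of a univalent map $\Phi$ on $\C^m$ \cite{RR}.  For large $j$ we have $B\subset\theta^{-j}(B)$ and $\Phi(L)\subset\theta^{-j}(B')\subset\Phi(\C^m)$.  Now apply (H3) and (H4).
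\end{proof}

\section{Extension of tubes}
\label{sec:tubes}

\noindent
In this section we extend embeddings that map a family of convex sets into the fibres of $\C\times\C^m$.  Let $\Sigma\subset\C$ be compact, and let $P\subset\C\times\C^m$ be a compact convex set containing $\Sigma\times\{0\}$.  A {\em family over} $\Sigma$ is a holomorphic map $g:P|\Sigma\to\C^m$ such that $(\zeta,w)\mapsto(\zeta,g_\zeta(w))$ is univalent.  It is {\em free of} a compact set $K\subset\C\times\C^m$ if, for each $\zeta\in\Sigma$, the sets $K_\zeta$ and $g_\zeta(P_\zeta)$ are disjoint and have polynomially convex union.

\begin{lemma}\label{lem:arc}
Let $g^0$ and $g^1$ be families over a Jordan arc $\gamma$, both free of $K$.  There is a sequence of holomorphic maps $\Theta:\C\to\Aut\C^m$ such that $\Theta_\zeta\to\Id$ uniformly on a neighbourhood of $K|\gamma$, and $\Theta_\zeta\circ g^0_\zeta\to g^1_\zeta$ uniformly on a neighbourhood of $P|\gamma$.
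\end{lemma}

\begin{proof}
Let $c^i(\zeta)=g^i_\zeta(0)$.  By (T3), the sections $c^0$ and $c^1$ are homotopic outside $K$ over each short subarc of $\gamma$.  Again by (T3), two such homotopies are homotopic with fixed ends near a common point of their subarcs.  Hence they can be joined to a homotopy $c^t$ over $\gamma$ that avoids $K$.  Let $L^t:\gamma\to GL_m(\C)$ be a homotopy between the derivatives of $g^0$ and $g^1$ at $w=0$.  By Mergelyan's theorem we may take $c^t$ and $L^t$ piecewise linear in $t$ and holomorphic near $\gamma$.

For a small $\tau>0$, connect $g^0$ to $g^1$ as follows.  First use $g^0_\zeta(sw)$, with $s$ decreasing from $1$ to $\tau$.  Then use $c^0+s^{-1}(g^0_\zeta(s\tau w)-c^0)$, with $s$ decreasing from $1$ to $0$.  Then use $c^t+\tau L^tw$, and finally reverse the first two steps for $g^1$.

All these families are free of $K$.  In the first and last steps this follows from (H3) and (H4).  In the other steps, the image of $P_\zeta$ is a small polynomially convex set near a point $c^t(\zeta)\notin K_\zeta$, and we use (H1), (H3), and compactness.  Polynomials are dense in $\mathscr C(\gamma)$, so a fibrewise convex set lying over $\gamma$ is polynomially convex.  Thus (T2) applies to the isotopy that is stationary near $K|\gamma$ and follows this path near the image of $g^0$.
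\end{proof}

\begin{lemma}\label{lem:cap}
Let $\Delta\subset\C$ be identified by a homeomorphism with a convex body in $\R^2$, and let $\xi$ be an affine function on this body that changes sign.  Assume that $\Delta\times\{0\}\subset P$.  Let $K$ be fibrewise convex, and let $g$ be a family over $\gamma=\{\xi=0\}$ that is free of $K$.  Then for some $\eta>0$ there is a sequence of families over $\{\xi\geq-\eta\}$, free of $K$, that converges uniformly to $g$ on a neighbourhood of $P|\{|\xi|\leq\eta\}$.
\end{lemma}

\begin{proof}
Choose a closed ball $B$ whose interior contains all the fibres of $K$ and $P$, and the sets $g_\zeta(P_\zeta)$, $\zeta\in\gamma$.  Let $\Phi$ be given by Lemma \ref{lem:FB}, and pick $p\in\Phi(\C^m\setminus B)$.  Both $g$ and the constant family $\Phi$ are free of $K\cup(\gamma\times\{p\})$ over $\gamma$.  Lemma \ref{lem:arc} gives $\eta>0$ and a sequence of maps $\Theta$ with the following properties, where $\Phi_\zeta=\Theta_\zeta^{-1}\circ\Phi$.
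\begin{itemize}
\item $\Theta_\zeta(K_\zeta)\subset B$ and $p\in\Phi_\zeta(\C^m)$ when $|\xi(\zeta)|\leq3\eta$.
\item $\Phi_\zeta\to g_\zeta$ uniformly near $P|\{|\xi|\leq3\eta\}$.
\end{itemize}
Fix a small closed Jordan neighbourhood $U$ of $\{|\xi|\leq\eta\}$, and then fix a late term of the sequence.

By Mergelyan's theorem there are polynomials $a:\C\to\C$ and $b:\C\to\C^m$, as small as we please on $U$, such that on the arc $\gamma'=\{\xi=2\eta\}$ the function $e^a$ is very small and $b(\zeta)$ is close to $\Phi_\zeta^{-1}(p)$.  Then
\[ g'_\zeta(w)=\Phi_\zeta\bigl(b(\zeta)+e^{a(\zeta)}w\bigr) \]
approximates $\Phi_\zeta$ on $U\times B$, and it maps $\gamma'\times B$ close to $p$, hence into $\Phi(\C^m)$.  The sets $\Phi^{-1}(g'_\zeta(B))$, $\zeta\in\gamma'$, are polynomially convex.  By Lemma \ref{lem:arc} with $K$ empty, $g'$ is a uniform limit near $\gamma'\times B$ of maps $g''_\zeta=\Phi\circ A_\zeta$, with $A:\C\to\Aut\C^m$ holomorphic.

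Glue $g'$ and $g''$ along a thin strip about $\gamma'$, to obtain a map on $(U\cup\{\xi\geq-\eta\})\times B$.  It takes $P_\zeta$ either to a set $\Phi_\zeta(L)$ with $|\xi(\zeta)|\leq3\eta$, or to a set $\Phi(L)$.  In both cases $L$ is polynomially convex.  By the choice of $\Phi$ and (H3), the new family is free of $K$.
\end{proof}

Now let $\Sigma_0\subset\Sigma$ be a pair of plane sets homeomorphic to the pair $[-1,0]\times[0,1]\subset[-1,1]\times[0,1]$.  Let $h$ be an entire function on $\C$ without critical points, and let $H\subset\C\times\C^m$ be fibrewise convex.  Let $P^\epsilon$ be the convex set whose fibres are the closed $\epsilon$-neighbourhoods of the fibres of $P$.  For a compact set $\Sigma'$ between $\Sigma_0$ and $\Sigma$, an {\em $\epsilon$-tube over} $\Sigma'$ is a family $g:P^\epsilon|\Sigma'\to\C^m$ such that
\begin{itemize}
\item $g_\zeta(P^\epsilon_\zeta)\subset H_{h(\zeta)}$ for $\zeta\in\Sigma_0$, and
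\item for each $c\in\C$, the set $H_c$ and the finitely many sets $g_\zeta(P^\epsilon_\zeta)$ with $\zeta\in\Sigma'\setminus\Sigma_0$ and $h(\zeta)=c$ are mutually disjoint and have polynomially convex union.
\end{itemize}

\begin{proposition}\label{pr:tube}
A $2\epsilon$-tube over a neighbourhood of $\Sigma_0$ in $\Sigma$ can be approximated uniformly on $P^\epsilon|\Sigma_0$ by $\epsilon$-tubes over $\Sigma$.
\end{proposition}

\begin{proof}
Regard $\Sigma$ as a rectangle.  It can be reduced to a subset of the given neighbourhood of $\Sigma_0$ by finitely many straight cuts, each removing a piece whose closure misses $\Sigma_0$ and is so small that $h$ is injective near it.  For instance, cut along sufficiently many tangents of closely spaced concentric circles, centred far to the left.  Hence it suffices to approximate an $\epsilon_1$-tube $g$ over $\Sigma'=\Sigma''\cap\{\xi\leq0\}$ by $\epsilon_2$-tubes over $\Sigma''$.  Here $\epsilon_2<\epsilon_1$, the set $\Sigma''$ is convex in the rectangle, and for some $\eta_0>0$ the set $\Delta^+=\Sigma''\cap\{\xi\geq-2\eta_0\}$ misses $\Sigma_0$ and $h$ is injective on it.

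For $\zeta\in\Delta=\Sigma''\cap\{\xi\geq-\eta_0\}$, let $K_\zeta$ be the union of $H_{h(\zeta)}$ and the sets $g_{\zeta'}(P^{\epsilon_1}_{\zeta'})$ with $\zeta'\in\Sigma'$, $\xi(\zeta')\leq-2\eta_0$, and $h(\zeta')=h(\zeta)$.  This defines a compact fibrewise convex set $K$, and $g$ is free of $K$ over $\{\xi=0\}$.  Apply Lemma \ref{lem:cap} with $P^{\epsilon_1}$ in place of $P$, and glue the resulting family to $g$.  If the approximation is close, the maps $\alpha$ and $\beta$ in (T1) take each $P^{\epsilon_2}_\zeta$ onto a polynomially convex subset of $P^{\epsilon_1}_\zeta$.  Each level set of $h$ meets $\Delta^+$ in at most one point, so (H3) shows that we have an $\epsilon_2$-tube over $\Sigma''$.
\end{proof}

\section{Approximate embeddings}
\label{sec:approx}

\noindent
We shall pass through compact sets that are not Stein compacts, so that maps defined on their pieces cannot be glued.  In this section we introduce a notion that lets us postpone the gluing.

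Let $S$ be a compact subset of a complex $n$-manifold $M$.  Consider a sequence of sets $D_k\subset\C^n$ and maps $\pi_k:D_k\to M$, not assumed continuous.  We call $\pi_k(p)$ the {\em position} of $p$.  A {\em chart} along a compact set $L\subset S$ is a sequence of univalent maps $f_k:U\to D_k$, defined for large $k$ on a fixed relatively compact neighbourhood $U$ of $L$, such that $\pi_k\circ f_k\to\Id$ uniformly, and such that for every $U'\Subset U$ we have $\pi_k^{-1}(U')\subset f_k(U)$ for large $k$.  A chart remains a chart when $U$ is shrunk.  The transition maps between two charts converge to the identity locally uniformly.

We call $(\pi_k)$ an {\em approximate embedding} of $S$ if the following conditions hold.
\begin{itemize}
\item[(A)] There is a chart along each point of $S$.
\item[(B)] If $E_k\subset D_k$ are compact and $\pi_k(E_k)\to S$, then $E_k^\vee\subset D_k$ for large $k$, and $\pi_k(E_k^\vee)\to S$.
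\end{itemize}
This depends only on the germ of $M$ along $S$, since points with position outside a neighbourhood of $S$ may be discarded.  By a diagonal argument, (B) says that for every neighbourhood $V'$ of $S$ there is a neighbourhood $V$ such that, for large $k$, every compact set $E\subset\pi_k^{-1}(V)$ has $E^\vee\subset\pi_k^{-1}(V')$.  If $\phi$ is admissible on $S$, then the constant sequence $\pi_k=\phi^{-1}$ is an approximate embedding, by (H1).

\begin{lemma}\label{lem:approx}
Let $(\pi_k)$ be an approximate embedding of $S$.
\begin{itemize}
\item[\rm (i)] If there are charts along $A$ and $B$, and $A\cup B$ is a Stein compact, then there is a chart along $A\cup B$.
\item[\rm (ii)] There is a chart along every compact set $F\subset S$ that is convex in some holomorphic coordinates.
\item[\rm (iii)] If $S=S_1\cup F$, where $S_1$ is compact and both $F$ and $F\cap S_1$ are compact and convex in the same coordinates, then $(\pi_k)$ is an approximate embedding of $S_1$.
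\end{itemize}
\end{lemma}

\begin{proof}
(i)  Enlarge $A$ and $B$ slightly within $A\cup B$ to obtain the separation condition in (T1), and glue the two charts.  The resulting maps $f_k$ satisfy $\pi_k\circ f_k\to\Id$.  Hence points with the same image are close together, and therefore equal, for large $k$.  The covering condition persists because $\alpha$ and $\beta$ tend to the identity.

(ii)  Otherwise, (i) and repeated bisection would give convex sets without a chart that shrink to a point, contrary to (A).

(iii)  Suppose that $\pi_k(E_k)\to S_1$, so that $\pi_k(E_k^\vee)\to S$.  Let $(f_k)$ be a chart along $F$, and let $u$ be a real affine function that is negative on $F\cap S_1$.  Let $U$ be a small compact neighbourhood of $F\cap\{u\geq0\}$, disjoint from $S_1$.  For large $k$, the set $E_k$ misses $f_k(U)$, and $u\circ f_k^{-1}<0$ on $E_k^\vee\cap f_k(\partial U)$.  By (H2), the same inequality holds on $E_k^\vee\cap f_k(U)$.  So $\pi_k(E_k^\vee)$ has no limit point in $F\cap\{u>0\}$.  As $u$ varies, these sets cover $F\setminus S_1$.
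\end{proof}

Let $N\subset M$ be a coordinate neighbourhood, identified with an open subset of $\C^n$.  Let $x$ be a nonconstant real affine function, and let $G\subset S\cap N\cap\{x=0\}$ be a compact convex set such that
\begin{equation}\label{eq:face}
S\cap N\subset G\cup\{x<0\}.
\end{equation}
Given a compact convex set $T\subset G\cup\{x>0\}$ in $\C^n$, we glue small neighbourhoods of $S$ in $M$ and of $G\cup T$ in $\C^n$ along a neighbourhood of $G$.  This gives a complex manifold containing a compact set that we denote by $S\cup T$.  We say that {\em approximate embeddings extend from $S$ to $S\cup T$} if for every approximate embedding of $S$ there is one of $S\cup T$ that has the same charts, up to shrinking, along compact subsets of $S\setminus G$.

\section{Extension across a box}
\label{sec:box}

\noindent
This section contains the main step of the proof.  Write the coordinates on $N$ as $(\zeta,w)\in\C\times\C^m$, with $\zeta=x+iy$.  A {\em box} is a set
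\[ F=\{x=0,\ |y|\leq a\}\times R, \]
where $a\geq0$ and $R$ is a product of $m$ closed rectangles containing $0$, possibly degenerate.

\begin{proposition}\label{pr:box}
If the set $G$ in \eqref{eq:face} is a box $F$, then approximate embeddings extend from $S$ to $S\cup T$.
\end{proposition}

\begin{proof}
Let $(\pi_k)$ be an approximate embedding of $S$, and let $(f_k)$ be a chart along $F$.  We denote the first coordinate of the target $\C^n$ by $h$, and the maximum norm on $\C^m$ by $\|\cdot\|$.

\smallskip\noindent
{\em Step 1: Choices independent of $k$.}
In the domain of the chart, choose a product of closed rectangles $N_0$ with $F\subset\Int N_0$.  We take it so thin in the $x$-direction that $S$ meets $\partial N_0$ only in the relative interior of the left side $\Lambda=N_0\cap\{x=-\delta_0\}$.  By (B), $S$ has a neighbourhood $V$ such that for large $k$,
\begin{equation}\label{eq:side}
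E^\vee\cap f_k(\partial N_0)\subset f_k(\Lambda)\quad\text{for all compact }E\subset\pi_k^{-1}(V).
\end{equation}

We may assume that $h\circ f_k$ is nonconstant on every slice of $N_0$ parallel to the $w_m$-axis.  Indeed, precompose $f_k$ with the map $p\mapsto p+\sum_{j=1}^n a_jw_m^j$, where the $a_j\in\C^n$ are very small.  Since $d(h\circ f_k)\neq0$, the first $n$ derivatives of the new function with respect to $w_m$ at $w_m=0$ depend submersively on $(a_j)$.  The slices form a family of dimension $n-1$, so for generic $(a_j)$ these derivatives never vanish simultaneously.

Choose $b>a$ and a product $R'\supset R$ of open rectangles such that $\{x=0,\ |y|\leq b\}\times\overline{R'}$ lies in $V\cap\Int N_0$.  Let $\psi$ be a product of Riemann maps from $R'$ onto $\{\|z\|<e^{2\sigma}\}$.  If $\sigma>0$ is small, there are numbers $r_0<r<r'<1$ with $\|\psi\|<r_0$ on $R$.  Put
\[ W=\{x=0,\ |y|\leq b,\ \|\psi(w)\|\leq e^\sigma\}. \]
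The convex hull of $W\cup(S\cap N_0)\cup\Lambda$ lies in $\{x\leq0\}$ and meets $\{x=0\}$ in $\conv W$.  Hence it has a compact convex neighbourhood $C$ such that $C\cap\{x\geq-\delta\}\subset\C\times R'$ for some $\delta\in(0,\delta_0)$.  We also require that $\|\psi\|<r_0$ on $S\cap N_0\cap\{x\geq-\delta\}$.  Choose $\lambda>0$ with $e^{2\sigma-\lambda\delta}<r_0$, and introduce on $\C\times R'$ the coordinates $(\zeta,z)$, where
\[ z=e^{\lambda\zeta}\psi(w). \]
Then $\|z\|<r_0$ on $S\cap N_0\cap\{x\geq-\delta\}$, and also wherever $x=-\delta$.

Let $\Pi\subset\C$ be a convex polygon containing the projection of $F\cup T$ in its interior, and let $P=\conv(F\cup T\cup(\Pi\times\{0\}))$.  Each $P^\epsilon$ is a neighbourhood of $F\cup T$.  Taking $\Pi$ and $\epsilon$ small, we arrange that for some $b_1<b$,
\[ P^{2\epsilon}\cap\{x=0\}\subset\{|y|<b_1,\ \|\psi(w)\|<r_0\}. \]
Fix $b_0>a$ with $i[-b_0,b_0]\subset\Int\Pi$.  Finally, fix a small $\delta_1\in(0,\delta)$, such that in particular $|y|<b_0$ on $S\cap N_0\cap\{x\geq-\delta_1\}$, and a small compact neighbourhood $V_1$ of $S$.

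From now on we transfer the coordinates to $f_k(N_0)$.  In the target, a condition such as $x\geq-\delta$ describes a subset of $f_k(N_0)$.  For each large $k$ we choose a large integer $d$.  Constants in $O(1/d)$ may depend on $k$, and we let $d=d_k$ grow so fast that all such terms tend to $0$.

\smallskip\noindent
{\em Step 2: The shears.}
Put $z_0=e^\zeta$ and
\[ v_j=z_j-z_{j-1}^d,\qquad j=1,\ldots,m. \]
The map $(\zeta,z)\mapsto(\zeta,v)$ is an automorphism of $\C^n$.  By induction on $j$,
\begin{equation}\label{eq:left}
\|v-z\|\to0\quad\text{uniformly where } x\leq-d^{-1/2}\text{ and }\min\{\|z\|,\|v\|\}\leq r.
\end{equation}
If $\|v\|\leq r'$ and $|z_m|\leq e^\sigma$, then descending induction gives $|z_j|\leq1+O(1/d)$ for $0\leq j<m$.  In particular, $x\leq O(1/d)$.  Therefore
\[ Q=\{x\geq-\delta_1,\ |y|\leq b,\ \|v\|\leq r,\ |z_m|\leq e^\sigma\} \]
is a compact subset of a small neighbourhood of $W$.

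Let $L\subset\C^n$ be the union of $Q$ and the closure of $\pi_k^{-1}(V_1)\setminus\{x>-\delta_1\}$.  If $\delta_1$ and $V_1$ are small enough and $k$ is large, then (A) shows that $L$ is a compact subset of $\pi_k^{-1}(V)$ whose part in $f_k(N_0)$ lies in $C$.  By \eqref{eq:side} and (H2), the part of $L^\vee$ in $f_k(N_0)$ also lies in $C$.  Hence $z$ and $v$ are defined near $L^\vee\cap\{x\geq-\delta\}$.  We claim that
\begin{equation}\label{eq:hull}
\|v\|\leq r\quad\text{and}\quad|z_m|\leq e^\sigma\quad\text{on }L^\vee\cap\{x\geq-\delta\}.
\end{equation}
These inequalities hold on $Q$.  On the rest of $L\cap\{x\geq-\delta\}$, and on $L^\vee\cap\{x=-\delta\}$, we have $\|z\|\leq r_0$, so they hold there by \eqref{eq:left}.  The claim follows from (H2).  Thus $L^\vee$ coincides with $Q$ in the region $\{x\geq-\delta_1,\ |y|\leq b\}$.

\smallskip\noindent
{\em Step 3: The end of $Q$ is a thin tube.}
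For $\Re s\geq0$ and $\|v\|\leq r'$, define
\[ s_m=s,\qquad s_{j-1}=\frac1d\bigl(s_j+\log(1-v_je^{-s_j})\bigr), \]
with the principal branch of the logarithm.  This makes sense because $\Re s_j\geq-O(1/d)$.  The point with $\zeta=s_0$ and the given $v$ has $z_j=e^{s_j}$ for all $j$.  Conversely, if $\|v\|\leq r'$ and $|z_m|\geq1$, then $|z_j|\geq1-O(1/d)$ for all $j$, and we recover $s$ from $s_0=\zeta$ and $s_j=ds_{j-1}-\log(1-v_j/z_j)$.  So $(s,v)$ are holomorphic coordinates on $\{|z_m|\geq1,\ \|v\|\leq r'\}$.  We have
\[ z_m=e^s,\qquad\zeta=d^{-m}s+O(1/d), \]
and the derivatives of $s_0,\ldots,s_{m-1}$ with respect to $s$ and $v$ are $O(1/d)$.

Consider $h$ as a function of $(s,v)$ over the strip $\{0<\Re s<\sigma,\ |\Im s|<b_1d^m\}$, and put $h_0(s)=h(s,0)$.  Then $h$ is bounded independently of $d$, and $h(s,v)-h_0(s)=O(1/d)$.  On any part of the strip of bounded height, $h_0'$ differs by $O(1/d)$ from one of the functions
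\[ s\mapsto e^s\frac{\partial h}{\partial z_m}(iy,z_1,\ldots,z_{m-1},e^s),\qquad|y|\leq b,\quad|z_1|=\cdots=|z_{m-1}|=1. \]
These form a compact family of $2\pi i$-periodic functions, none identically zero by Step 1.  Hence there is $\eta>0$, independent of $d$, such that each of them has modulus greater than $2\eta$ on some vertical line in $\{\sigma/3\leq\Re s\leq2\sigma/3\}$, and on a periodic family of horizontal segments crossing this region.  Cover the strip by windows of height $30$, with consecutive windows overlapping by $15$.  The vertical lines belonging to consecutive windows are joined by a horizontal segment in the overlap.  We thus find a simple polygonal arc in
\[ \{\sigma/3\leq\Re s\leq2\sigma/3,\ |h_0'|>\eta\} \]
that crosses the polygon $d^m\Pi$ from bottom to top.

Thicken this arc slightly to a closed band $d^m\Sigma_0$ crossing $d^m\Pi$.  Let $\Sigma$ be the union of $\Sigma_0$ and the part of $\Pi$ to its right.  Then
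\[ \Pi\cap\{x\geq\sigma d^{-m}\}\subset\Sigma\setminus\Sigma_0\subset\Sigma\subset\{x>0\}. \]

Within a distance of the arc that is independent of $d$, the implicit function theorem gives a holomorphic function $u(s,v)$ with $h(s+u,v)=h_0(s)$.  Both $u$ and $\partial u/\partial s$ are $O(1/d)$.  Let $\chi(s)$ be a cutoff function supported there, equal to $1$ near the band, with gradient bounded independently of $d$.  Approximating $\log h_0'$ near the band by a polynomial, we obtain an entire function $h_1$ without critical points such that $h_1=h_0\circ\kappa$ near the band.  Here $\kappa$ is holomorphic and as close to the identity as we wish.  Extend $\kappa$ by a cutoff to a diffeomorphism that is within $1/d$ of the identity in the $\mathscr C^1$ norm, and set
\[ \theta_v(t)=\kappa(t)+\chi(\kappa(t))\,u(\kappa(t),v). \]
This is a compactly supported diffeomorphism of the right half-plane.  It is $O(1/d)$-close to the identity in $\mathscr C^1$, and it depends holomorphically on $v$.

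Define smooth coordinates $(\omega,v)$ by $s=\theta_v(d^m\omega)$.  Then $\omega=\zeta+O(1/d)$.  Over a neighbourhood $O$ of $\Sigma_0$ these coordinates are holomorphic, and $h=h_1(d^m\omega)$ there.  By \eqref{eq:hull}, for $\omega\in O$ the set
\[ Q^\omega=\{\omega\}\times\{\|v\|\leq r\} \]
is open and closed in the fibre of $L^\vee$ that contains it.

\smallskip\noindent
{\em Step 4: Extending the tube.}
Let $O'\subset O$ be a small open neighbourhood of the right edge of $\Sigma_0$, with $O'\cap\Pi\subset\Sigma$.  Let $H$ be obtained from $L^\vee$ by removing the sets $Q^\omega$ with $\omega\in O'\setminus\Sigma_0$.  We have removed a relatively open set, so $H$ is compact.  It is fibrewise convex by (H3).

Over $O$, write the point with coordinates $\omega$ and $v=e^{\lambda\omega}\psi(w)$ as $(h_1(d^m\omega),g_\omega(w))\in\C\times\C^m$.  The set $e^{\lambda\omega}\psi(P^{2\epsilon}_\omega)$ is polynomially convex and lies in $\{\|v\|<r\}$.  By (H3) and (H4), $g$ is a $2\epsilon$-tube over a neighbourhood of $\Sigma_0$ in $\Sigma$, relative to $H$ and the function $h_1(d^m\omega)$.  Proposition \ref{pr:tube} gives an $\epsilon$-tube $\tilde g$ over $\Sigma$.  It is as close to $g$ over $\Sigma_0$ as we wish, with $k$ and $d$ already fixed.  Put
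\[ \Xi(\omega,w)=\bigl(h_1(d^m\omega),\tilde g_\omega(w)\bigr). \]

Say that a point with $\|v\|\leq r$ lies {\em beyond the band} if $|z_m|\geq1$ and $\omega\in\Sigma\setminus\Sigma_0$.  We define $D_k'$ and the new positions $\pi_k'$ on three sets.
\begin{itemize}
\item[(1)] On $\pi_k^{-1}(V_1)\setminus\{x>-\delta_1\}$, let $\pi_k'=\pi_k$.
\item[(2)] A point of $Q\cap\{x>-\delta_1,\ |y|\leq b_0\}$ that is not beyond the band is given the position $(\zeta,w)$ for which $e^{\lambda\zeta}\psi(w)=v$.
\item[(3)] On $\Xi(P^\epsilon|(\Sigma\setminus\Sigma_0))$, let $\pi_k'=\Xi^{-1}$.
\end{itemize}
The first two sets lie in $H$.  By the definition of a tube, the third is disjoint from $H$, and $\Xi^{-1}$ is well defined on it.  We discard points whose position lies outside the manifold containing $S\cup T$.

\smallskip\noindent
{\em Step 5: Condition {\rm(A)}.}
By \eqref{eq:left}, the old charts along compact subsets of $S\setminus F$ are charts for $(\pi_k')$.  The maps $\Xi$ are charts along the points of $T\setminus F$, since $x\leq O(1/d)$ on the set (2).  It remains to find a chart along $F$.

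We first weld the coordinates $(\zeta,v)$ and $(\omega,v)$.  Let $\mu(\omega,v)$ be the Beltrami coefficient of $\omega\mapsto\theta_v(d^m\omega)$.  It is $O(1/d)$, compactly supported in $\omega$, holomorphic in $v$, and zero over $O$.  The standard complex structure has $d\omega+\mu\,d\bar\omega$ and the $dv_j$ as a basis of $(1,0)$-forms.  Choose a smooth function $\chi_1(\omega)$ with values in $[0,1]$, equal to $1$ on $\Pi\setminus\Sigma$ and to $0$ on $\Sigma\setminus\Sigma_0$.  Replacing $\mu$ by $\chi_1\mu$ defines an almost complex structure $J'$ on the $(\zeta,v)$-space $\P_1\times\{\|v\|<r\}$.  It is integrable because $\chi_1\mu$ is holomorphic in $v$.  It is standard outside the support of $\mu$ and over $(\Pi\setminus\Sigma)\cup\Sigma_0$.  Over $\Sigma$, the coordinates $(\omega,v)$ are $J'$-holomorphic.

The projection to $v$ is a proper $J'$-holomorphic submersion whose fibres are spheres, so it is locally trivial by the Fischer-Grauert theorem.  The sections $\zeta=-1,-2,\infty$ are holomorphic.  Hence the uniformising coordinate $\hat\zeta$ of the fibres that agrees with $\zeta$ on these sections is $J'$-holomorphic.  On each fibre, $\zeta\mapsto\hat\zeta$ is a normalised quasiconformal map with dilatation $1+O(1/d)$.  Therefore $\hat\zeta\to\zeta$ uniformly in the spherical metric, uniformly in $v$.

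Let $U$ be a fixed small compact convex neighbourhood of $F$.  Identify $(\zeta',w)\in U$ with the point at which $\hat\zeta=\zeta'$ and $v=e^{\lambda\zeta'}\psi(w)$.  We then have two univalent maps into $\C^n$.  The first is defined on the part of $U$ not beyond the band, and sends a point to the point of $Q$ with the same coordinates $(\zeta,v)$.  The second is defined over $\Sigma$, and equals $\Xi(\omega,\psi^{-1}(e^{-\lambda\omega}v))$.  The composition of either map with $\pi_k'$ tends to the identity.  Together they cover all points of $D'_k$ with position in a given compact subset of $\Int U$, for large $k$.

Over $\Sigma_0$ the two maps are as close as we please.  Two disjoint arcs running along the interior of the band decompose $U$ as in (T1).  For each $k$, we may therefore glue the two maps with $\alpha$ and $\beta$ as close to the identity as we please.  As in Lemma \ref{lem:approx}(i), the result is a chart along $F$.

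\smallskip\noindent
{\em Step 6: Condition {\rm(B)}.}
Let $E_k\subset D_k'$ be compact, with $\pi_k'(E_k)\to S\cup T$.  By (H3), $E_k^\vee$ is the union of $Y_k=(E_k\cap H)^\vee$ and the hulls of the intersections of $E_k$ with the individual cross-sections in (3).  By (H4), the positions of the latter hulls lie in the convex hulls of the corresponding fibres of $\pi_k'(E_k)$.  These tend to $F\cup T$, since the fibres of $F\cup T$ are convex.  It remains to treat $Y_k$.  Note that $\pi_k'(E_k\cap H)\to S$.

Let $Z\subset\C^n$ be the closure of the image, in the coordinates $(\zeta,z)$, of
\[ (S\cap N_0\cap\{x\geq-\delta\})\cup(N_0\cap\{x=-\delta,\ w\in R'\}). \]
By the definition of $\pi_k'$ and \eqref{eq:left}, the $(\zeta,v)$-images of $E_k\cap H\cap\{x\geq-\delta\}$ and of $Y_k\cap\{x=-\delta\}$ tend to $Z$.  By (H2), the $(\zeta,v)$-image of $Y_k\cap\{x\geq-\delta\}$ tends to the polynomial hull $\widehat Z\subset\{x\leq0\}$.  Multiplying polynomials by powers of $e^\zeta$, we see that $\widehat Z\cap\{x=0\}$ is the hull of $Z\cap\{x=0\}$.  The latter set is the image of $F$, which is polynomially convex.  Consequently,
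\begin{equation}\label{eq:nearF}
\begin{gathered}
\text{the $(\zeta,v)$-image of }Y_k\cap\{x\geq-d^{-1/2}\}\\
\text{tends to the $(\zeta,z)$-image of }F.
\end{gathered}
\end{equation}
In particular, for large $k$ this part of $Y_k$ lies in $Q\cap\{|y|<b_0\}$.  Since $Y_k\subset H$, the points of $Y_k$ beyond the band form an open and closed subset of $Y_k$.  This subset misses $E_k\cap H$, so it is empty by (H3).  Thus $Y_k\cap\{x\geq-d^{-1/2}\}$ lies in the set (2), and its positions tend to $F$.

By (H2), the rest of $Y_k$ lies in the fibrewise hull of
\[ \bigl((E_k\cap H)\setminus\{x>-d^{-1/2}\}\bigr)\cup\bigl(Y_k\cap\{x=-d^{-1/2}\}\bigr). \]
By \eqref{eq:left} and \eqref{eq:nearF}, the {\em old} positions of this compact set tend to $S$.  By (B) for $(\pi_k)$, so do the old positions of the rest of $Y_k$.  Using \eqref{eq:left} once more, we conclude that the rest of $Y_k$ lies in the sets (1) and (2), and that its new positions tend to $S$.
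\end{proof}

\section{The noncritical case}
\label{sec:noncritical}

\noindent
In this section we pass from boxes to polytopes, and then to arbitrary noncritical extensions.  Polytopes are compact and convex, and may have any dimension.

\begin{proposition}\label{pr:polytope}
In the situation of \eqref{eq:face}, suppose that $S\cap N$ lies in a polytope $C\subset\{x\leq0\}$ with $C\cap\{x=0\}=G\neq\varnothing$.  Then approximate embeddings extend from $S$ to $S\cup T$.
\end{proposition}

\begin{proof}
We use induction on $\dim G$.  Place the origin in $G$, write $x=\Re\zeta$ with $\zeta$ complex linear, and let $V$ be the real span of $G$.  Either $V\subset\ker\zeta$, or $V=\R e\oplus(V\cap\ker\zeta)$ with $\zeta(e)=i$.  Complete $\zeta$ to linear coordinates $(\zeta,w)$ in which $V\cap\ker\zeta=\C^p\times\R^q\times\{0\}$, with $w(e)=0$ in the second case.  Then there is a box $F$ with $G\subset F\subset V$.  If $\dim G=0$, then $F=G$, and Proposition \ref{pr:box} applies.

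Otherwise, let $\lambda_1\leq0,\ldots,\lambda_r\leq0$ be the inequalities corresponding to the facets of $G$ in $V$, with each $\lambda_j$ extended to a real affine function on $\C^n$.  Put
\[ F_j=F\cap\bigcap_{i>j}\{\lambda_i\leq0\},\qquad G_j=F_j\cap\{\lambda_j=0\},\qquad T_j=F_j\cap\{\lambda_j\geq0\}. \]
Then $F_0=G$, $F_r=F$, $F_j=F_{j-1}\cup T_j$, and $\dim G_j<\dim G$.

Near $F_{j-1}$, the set $S\cup F_{j-1}$ lies in the polytope $C_j=\conv(C\cup F_{j-1})$.  For large $t$, the function $x_j=\lambda_j+tx$ is negative at every vertex of $C$ outside $G$, and it equals $\lambda_j$ on $V$.  Hence $C_j\subset\{x_j\leq0\}$ and $C_j\cap\{x_j=0\}=G_j$, while $T_j\subset G_j\cup\{x_j>0\}$.  By the induction hypothesis, approximate embeddings extend from $S\cup F_{j-1}$ to $S\cup F_j$.

After $r$ steps we have an approximate embedding of $S\cup F$.  Proposition \ref{pr:box} gives one of $S\cup F\cup T$.  Since $F\cap(S\cup T)=G$, this is also an approximate embedding of $S\cup T$, by Lemma \ref{lem:approx}(iii).  None of the steps changes the charts along $S\setminus G$.
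\end{proof}

\begin{theorem}\label{th:noncritical}
Let $X$ be a Stein manifold of dimension $n\geq3$.  Let $\rho$ be a smooth strongly plurisubharmonic function on an open subset of $X$, without critical values in $[a,b]$, such that $\{\rho\leq b\}$ is compact and $\cO(X)$-convex.  Then every admissible map on $\{\rho\leq a\}$ can be approximated, uniformly on a neighbourhood of this set, by admissible maps on $\{\rho\leq b\}$.
\end{theorem}

\begin{proof}
By the decomposition into convex bumps \cite[\S5.10]{Fbook}, it suffices to pass from $A$ to $A'$, where $A\subset A'$ are compact $\cO(X)$-convex strongly pseudoconvex domains of the following kind.  There are a coordinate neighbourhood $N$, in which both boundaries are strongly convex, and a real affine function $\lambda$, such that $A\cap N\cap\{\lambda\geq-2\}$ and $A'\cap N\cap\{\lambda\geq-2\}$ are compact and convex, and $A'\setminus A\subset N\cap\{\lambda>0\}$.

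Let $\phi$ be admissible on $A$.  Then it is admissible on every compact $\cO(X)$-convex subset of a neighbourhood $U$ of $A$.  Choose real affine functions $\mu_1,\ldots,\mu_r$, negative on $A\cap N\cap\{\lambda\geq-2\}$, such that the part of $A'\cap N\cap\{\lambda\geq-2\}$ where all $\mu_i\leq0$ lies in $U$.

Enlarge $A'$ slightly to a sublevel set of its defining function.  Then cut off finitely many small convex caps that miss $A'$ and cover the part of the new boundary in $N\cap\{\lambda\geq-1\}$.  Cutting off a cap preserves $\cO(X)$-convexity, by the local maximum principle.  We obtain a compact $\cO(X)$-convex set $A''\supset A'$ such that $C=A''\cap N\cap\{\lambda\geq-1\}$ is a polytope.  Put
\[ A_j=A''\setminus\bigcup_{i>j}\bigl(C\cap\{\mu_i>0\}\bigr),\qquad j=0,\ldots,r. \]
If $A''$ is close enough to $A'$, then the sets $C\cap\{\mu_i\geq0\}$ lie in $\{\lambda>-\frac12\}$, and $A_0$ is an $\cO(X)$-convex subset of $U$.

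Thus $\phi^{-1}$ is an approximate embedding of $A_0$.  Applying Proposition \ref{pr:polytope} to each proper inclusion $A_{j-1}\subset A_j$, we get an approximate embedding of $A''=A_r$.  The constant sequence $\phi$ is still a chart along $A\cup\overline{A''\setminus C}$.  By Lemma \ref{lem:approx} there is a chart along $C$, and hence a chart $(f_k)$ along $A''$.  Comparing the two charts, we see that $f_k\to\phi$ near $A$.  By (B), the set $f_k(A'')^\vee$ lies in the image of $f_k$ for large $k$.  By (H4), $f_k$ is then admissible on $A''$, and so on $A'$.
\end{proof}

\section{The critical case and proofs of the main results}
\label{sec:critical}

\noindent
In this section we show that admissibility can be retained when a totally real handle is attached, and we complete the proofs.  The first two results are fibrewise counterparts of theorems of Forstneri\v c \cite{F1994} and of L\o w and Wold \cite{LW} on generic polynomial convexity.  We need them in the top dimension $n$ as well, so we give direct proofs.

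\begin{lemma}\label{lem:PL}
Let $K\subset\C^n$ be fibrewise convex, and let $f$ be a smooth map into $\C^n$ from a neighbourhood of a closed ball $E\subset\R^q$, $q\leq n$.  There are Lipschitz maps $\ell$, converging to $f$ near $E$ in the Lipschitz norm, such that $(K\cup\ell(E))^\vee\to K\cup f(E)$.
\end{lemma}

\begin{proof}
Take a periodic triangulation of $\R^q$, scaled by a small factor $\delta$, and consider the $q$-simplices $\sigma$ near $E$.  Let $\ell$ be affine on each of them and differ from $f$ by at most $\delta^2$ at the vertices.  Then $\ell\to f$ in the Lipschitz norm as $\delta\to0$.

Let $\Pi_\sigma$ be the real affine span of $\ell(\sigma)$, let $V_\sigma$ be the space of vectors in $\{0\}\times\C^m$ parallel to $\Pi_\sigma$, and let $Z_\sigma=\Pi_\sigma+iV_\sigma$.  The nonempty fibres of $Z_\sigma$ are complex affine subspaces.  For generic values at the vertices, $\dim V_\sigma=\max\{q-2,0\}$, so $Z_\sigma$ has real codimension at least $2$ in $\C^n$.  The images of disjoint simplices can be translated independently.  Hence, generically, the spaces $Z_\sigma$ of any $n+1$ mutually disjoint simplices have no common point.

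Let $p\in(K\cup\ell(E))^\vee$.  For each $\sigma$ with $p\notin Z_\sigma$, choose a complex affine function on the fibre through $p$ that vanishes on $Z_\sigma$ but not at $p$.  Multiplying the powers of an arbitrary polynomial by the product of these functions, we see that $p$ lies in the fibrewise hull of $K$ together with those sets $\ell(\sigma\cap E)$ for which $p\in Z_\sigma$.  A maximal disjoint collection of these simplices has at most $n$ members, and each of the others meets one of them.  So $p$ lies in the fibrewise hull of the union of $K$ and at most $n$ balls of radius $O(\delta)$, centred on $f(E)$.  The union of $K$ and a finite set is fibrewise convex, so the lemma follows from (H1) and compactness.
\end{proof}

We shall use Mergelyan's theorem on handlebodies \cite[\S3.8]{Fbook} in the following form.  Let $A$ be a compact strongly pseudoconvex domain in $X$ and $E$ be a totally real disc with boundary in $A$, such that $A$ and $A\cup E$ are $\cO(X)$-convex.  A smooth map that is holomorphic near $A$ and $\bar\partial$-flat along $E$ can be approximated on $A\cup E$, together with its differential, by maps holomorphic on $A\cup E$.

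\begin{proposition}\label{pr:handle}
Let $A\subset A_1\subset A_2$ be compact $\cO(X)$-convex strongly pseudoconvex domains, each in the interior of the next.  Let $E$ be a closed ball in $\R^q$ in some holomorphic coordinates, with boundary in $A$, such that $A\cup E$ and $A_1\cup E$ are $\cO(X)$-convex.  Let $f$ be univalent on $A_2\cup E$ and admissible on $A_2$.  Then $f$ can be approximated on $A_1\cup E$, together with its differential, by univalent maps that are admissible on $A\cup E$.
\end{proposition}

\begin{proof}
Let $U$ be a neighbourhood of $A_2\cup E$ on which $f$ is univalent.  Take $\ell$ from Lemma \ref{lem:PL} with $K=f(A_2)$, so that $(K\cup\ell(E))^\vee\subset f(U)$.  Let $\chi$ be a cutoff function that vanishes near $A_1$ and equals $1$ near $E\setminus\Int A_2$.  Then $f+\chi(\ell-f)$ maps $E$ into $K\cup\ell(E)$.  Mollify the second term and compose with $f^{-1}$.  This gives a smooth map on $E$ that is $\mathscr C^1$-close to the inclusion and equals it near $A_1$.  Extend it to be the identity near $A_1$ and $\bar\partial$-flat along $E$, with differential close to the identity.

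By Mergelyan's theorem and (H1), we obtain a univalent map $\iota$ on $A_1\cup E$, as $\mathscr C^1$-close to the identity there as we wish, such that
\[ f(\iota(A\cup E))^\vee\subset f(U). \]
By (H4), the preimage of this hull under $f$ lies in the $\cO(X)$-hull $Y$ of $\iota(A\cup E)$.  We claim that $Y\subset\iota(A_1\cup E)$.  Then (H4), applied to $f\circ\iota$, shows that $f\circ\iota$ is admissible on $A\cup E$.

As $\iota$ tends to the identity, $Y\to A\cup E$.  So a point $p\in Y\setminus\iota(A_1)$ is close to $E$, and a closed coordinate ball $B$ of fixed small radius about $p$ misses a fixed neighbourhood of $A$.  By Kirszbraun's theorem, $\iota(E)$ lies in the graph over $\R^n$ of a uniformly small map with Lipschitz constant $\frac12$.  Let $a$ be the point of this graph with $\Re a=\Re p$, and let
\[ u(z)=-\Re\sum_{j=1}^n(z_j-a_j)^2. \]
Then $u(p)=|p-a|^2$, while $u<0$ on $\iota(E)\setminus\{a\}$.  Also, $u<0$ on $Y\cap\partial B$, because this set is close to $\R^n$.  The local maximum principle forces $p=a\in\iota(E)$.
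\end{proof}

\begin{proof}[Proof of Theorems \ref{th:OP} and \ref{th:main}]
Choose a strongly plurisubharmonic Morse exhaustion $\rho$ of $X$ with a regular sublevel set that contains $K$ and is so close to $K$ that $f$ is admissible on it, with constant homotopy.  We may assume that each critical level contains one critical point, near which $\rho$ is in quadratic normal form \cite[\S3.10]{Fbook}.

We construct admissible maps on larger and larger regular sublevel sets.  Each approximates the previous one and is homotopic to $f$ through formal embeddings.  Between critical levels we use Theorem \ref{th:noncritical}.  The homotopy condition persists, because the larger sublevel set can be isotoped into the smaller one.

Now suppose that we must pass a critical value, say $0$, and let $E$ be the local stable disc of the critical point.  It is a ball in $\R^q$, $q\leq n$, in the normal coordinates.  We use the following facts from \cite[\S6]{F2003} and \cite[\S\S3.10--3.11]{Fbook}.  For small $t>0$, the set $\{\rho\leq-t\}\cup E$ is $\cO(X)$-convex.  For small $c>0$ there are $t\in(0,c)$ and a strongly plurisubharmonic function $\tau$, without critical values in $(0,2c]$, such that $\{\tau\leq2c\}$ is compact and $\cO(X)$-convex, and
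\[ \{\rho\leq-c\}\cup E\subset\{\tau\leq0\}\subset\{\rho\leq-t\}\cup E,\qquad\{\rho\leq c\}\subset\{\tau\leq2c\}. \]
Let $A$, $A_1$, $A_2$, $A_3$ be the sublevel sets of $\rho$ at $-t$, $-t/2$, $-t/3$, $-t/4$.  By Theorem \ref{th:noncritical}, we may assume that our map $\phi$ is admissible on $A_3$.

By isotopy extension and homotopy extension, $\phi$ extends to a formal embedding of $X$ homotopic to $f$.  The homotopy of almost complex structures lifts to a homotopy of real isomorphisms from $d\phi$ to a complex linear one, constant near $A_3$.  Restricted to $TE$, it deforms $d\phi$ to a totally real monomorphism.  Gromov's h-principle for totally real embeddings (\cite[\S2.4.5]{Gromov}, \cite[Chapter 7]{CE}) says that an embedding equipped with such a homotopy can be deformed to a totally real embedding equipped with the constant homotopy.  The deformation is through such pairs, is $\mathscr C^0$-small, and is fixed near $A_3$.

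By homotopy lifting, applied backwards from the complex linear end, the deformation extends to the directions normal to $E$.  By the tubular neighbourhood theorem, it then extends to a deformation of formal embeddings near $A_3\cup E$.  At its end, $d\phi$ is complex linear along $E$, and we may take $\phi$ to be $\bar\partial$-flat there.  Mergelyan's theorem replaces $\phi$ by a univalent map on $A_3\cup E$ that is admissible on $A_2$.  Proposition \ref{pr:handle} makes it admissible on $A\cup E$, and hence on $\{\tau\leq\eta\}$ for some $\eta>0$.  These approximations are in the $\mathscr C^1$ sense, so they preserve the homotopy condition.  Theorem \ref{th:noncritical}, applied to $\tau$, now takes us to $\{\rho\leq c\}$.

If each approximation is close enough, the maps converge locally uniformly to a univalent map $\phi:X\to\C^n$.  Admissibility and the homotopy condition on a sublevel set are stable under small perturbations on a larger sublevel set, so $\phi$ satisfies (a) and (b).  This proves Theorem \ref{th:OP}.  Theorem \ref{th:main} is the case $K=\varnothing$.
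\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contractible}]
A regular sublevel set of $\rho$ is built from handles of index at most $n$.  So $X$ is obtained from the complement of its interior by attaching handles of index at least $n\geq3$.  This complement is therefore connected and simply connected.  By Stallings' theorem \cite{Sta}, a contractible open manifold of dimension at least $5$ that is simply connected at infinity is diffeomorphic to Euclidean space.  Let $f:X\to\C^n$ be an orientation-preserving diffeomorphism.  Since $X$ is contractible, $f^*J_{\rm st}$ is homotopic to $J$, and Theorem \ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Loewner}]
Let $(\varphi_{s,t})$ be an evolution family on the domain $D$.  By \cite{ABHK}, there is a continuous family of univalent maps $g_t:D\to X$, $t\geq0$, into a complex $n$-manifold $X=\bigcup_t g_t(D)$, with $g_s=g_t\circ\varphi_{s,t}$.  The manifold $X$ is Stein; see \cite{ABW} and \cite[\S6]{GP}.

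On a compact domain $A\subset X$, the maps $g_t^{-1}$ for large $t$ form an isotopy of univalent maps into $\C^n$.  They determine a homotopy class of formal embeddings of $A$, and these classes are compatible with restriction.  By isotopy extension and homotopy extension, we can choose representatives on an exhausting sequence of domains, each extending the previous one.  Thus $X$ has a formal embedding, and hence a univalent map $\phi:X\to\C^n$.  The maps $\phi\circ g_t$ form the required Loewner chain.
\end{proof}

\end{document}
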